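\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\thick}{thick}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}

\title[Good reduction of derived categories of curves]
{A N\'eron--Ogg--Shafarevich criterion for derived categories of curves}
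\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F08; Secondary 14A22, 14H10, 11G20, 16E45}
\keywords{Derived category, $A_\infty$-algebra, good reduction, curve of compact type, exceptional object}

\begin{document}

\begin{abstract}
We consider a smooth projective curve $C$ of genus $\ge 2$ over a henselian discretely valued field with algebraically closed residue field. We prove that if the Jacobian of $C$ has good reduction, then the derived category of $C$ is the generic fiber of a smooth and proper dg-category over the valuation ring, even when $C$ itself has bad reduction. Over a complete field of characteristic zero the converse also holds. We extend this criterion to varieties whose derived categories are glued from curves and points. We also show that the derived category of a curve with complex multiplication extends to a smooth and proper dg-category over the ring of integers of a number field.
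\end{abstract}

\maketitle

\centerline{\sc Introduction}

\medskip

The derived category $D^b(C)$ of a smooth projective curve $C$ of genus $g\ge2$ determines the curve (see \cite{BO}), and is in turn described by the $A_\infty$-algebra $\Ext^*(G,G)$ of any generator $G$. So the moduli space of curves is a part of the moduli of smooth and proper $A_\infty$-algebras, and one would like to know how it sits there. Fisette and Polishchuk \cite{FP} studied the generators $G=\OO_C\oplus\OO_{p_1}\oplus\ldots\oplus\OO_{p_g}$ with $h^0(p_1+\ldots+p_g)=1$. For these the associative algebra $\Ext^*(G,G)$ does not depend on the curve, and they asked which $A_\infty$-structures on it are geometric. Polishchuk \cite{Pol} proved, under a mild restriction on the characteristic, that all of them are, provided singular curves are allowed. Thus, as long as this associative algebra is kept fixed, a curve can degenerate only to a curve.

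In this paper we let the $\Ext$-algebra jump, and we determine when a degenerating curve has a smooth and proper limit. Let $R$ be a henselian discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. For a smooth projective variety $V$ over $K$ we say that $D^b(V)$ has \emph{good reduction} if there is a smooth and proper dg-algebra $A$ over $R$ with $\Perf(A\ot_RK)\simeq D^b(V)$ as dg-categories over $K$.

Our main result is that \emph{$D^b(C)$ has good reduction whenever the Jacobian of $C$ has good reduction} (see Theorem \ref{main-thm}). This holds in any characteristic and requires no extension of $K$. When $K$ is complete of characteristic zero, the converse follows from known results on cyclic homology and $K$-theory, and we obtain the equivalences
\begin{align*}
D^b(C)\text{ has good reduction}
&\iff \Jac(C)\text{ has good reduction}\\
&\iff H^1(C_{\overline K},\Q_\ell)\text{ is unramified},
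\end{align*}
where $\ell$ is invertible in $k$ (see Theorem \ref{criterion-thm}). The second equivalence is the classical criterion of N\'eron, Ogg and Shafarevich \cite{ST}.

For the curve itself there is no such criterion. The Jacobian has good reduction as soon as $C$ has stable reduction of compact type, and to detect good reduction of $C$ one needs nonabelian quotients of the fundamental group (see \cite{Oda}, \cite{AIK}). So although $D^b(C)$ remembers the curve, its reduction is governed by the Jacobian. For example, when a curve of genus $2$ breaks into two elliptic curves, its derived category has a smooth and proper limit.

We give two applications. The criterion extends to varieties whose derived categories have semiorthogonal decompositions into curves and points (see Corollary \ref{gluing-cor}). Also, if a curve over a number field has a Jacobian with complex multiplication, then after a finite extension its derived category extends to a smooth and proper dg-category over the whole ring of integers (see Corollary \ref{global-cor} and Remarks \ref{final-rems}).

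The closest earlier work is that of Kuznetsov and Shinder \cite{KS} and of Alexeev and Kuznetsov \cite{AK}. The former obtain smooth and proper families of categories from degenerations by passing to the orthogonal of exceptional objects supported on the special fiber. We borrow this idea from them. For curves such objects are provided by rational tails. Alexeev and Kuznetsov consider a degeneration to two smooth curves meeting at one point. They construct a smooth and proper family whose general fiber is the \emph{augmented} curve, that is, $D^b(C)$ glued with an extra exceptional object (see \cite[Thm.\ 5.11]{AK}), and they expect similar families for other degenerations of compact type. Our theorem covers all degenerations of compact type, and it shows that no augmentation is needed.

The idea of the proof is the following. Let $\cC$ be a regular model of $C$ whose special fiber is a tree of smooth curves $C_0,\ldots,C_n$. If $C_1,\ldots,C_n$ were rational, the subcategory generated by their structure sheaves would have a full exceptional collection, and its orthogonal would be the required model. What prevents this in general are the spaces $H^1(C_v,\OO)=\Ext^1(\OO_{C_v},\OO_{C_v})$. We remove them by adjoining to $\Perf(\cC)$ null-homotopies of suitable morphisms $Y\to X$, with $Y$ supported on the special fiber. This does not change the generic fiber and creates no new singularities, but to keep the category proper we need $\Hom(X,Y)=0$. The main point is that this vanishing can be forced by first adjoining morphisms from $Y$ to some points of $C_0$ (see Proposition \ref{key-prop}).

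Here is the plan of the paper. Section \ref{mod-sec} studies the operation of adjoining a morphism. Section \ref{curves-sec} contains the computations on a degeneration of compact type. In Section \ref{model-sec} we construct the smooth and proper model. Section \ref{criterion-sec} gives the converse and the applications.

\medskip

\noindent
{\it Notation and conventions}. We keep the notation $R$, $K$, $k$ throughout, and $t$ is a uniformizer. Curves over a field are smooth, projective and geometrically connected, unless they occur as special fibers. All functors are derived. We write $\Hom$ for complexes of morphisms and $\Ext^*$ for their cohomology, and the vanishing of a complex means that it is acyclic. We denote by $\thick(\cdot)$ the thick subcategory generated by a set of objects.

Our dg-categories are small and $R$-linear, and their complexes of morphisms consist of free $R$-modules. We do not distinguish between a dg-category $\cA$ and its category of perfect modules. Modules are right modules unless stated otherwise, and an object $V$ is identified with the module $U\mapsto V(U)=\Hom(U,V)$. We say that $\cA$ is \emph{proper} if all its complexes of morphisms are perfect over $R$, and \emph{smooth} if its diagonal bimodule is perfect. We set $\cA_K=\cA\ot_RK$ and $\cA_k=\cA\ot_Rk$. An object is \emph{torsion} if it becomes zero in $\cA_K$. A \emph{$k$-linear} module is a module over $\cA_k$. Morphisms between $k$-linear modules are always computed over $\cA$.

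\section{Modifications of dg-categories}\label{mod-sec}

\subsection{Adjoining a morphism}

Let $\cA$ be a proper dg-category and $f:Y\to X$ a closed morphism of degree $0$. Let $\cA'$ be obtained from $\cA$ by freely adjoining a morphism $a:Y\to X$ of degree $-1$ with $da=f$. This operation is standard; for $f=\operatorname{id}$ it is Drinfeld's quotient \cite{Dr}. We call $\cA'$ an \emph{elementary modification} of $\cA$, with \emph{source} $Y$ and \emph{target} $X$, if
$$Y\text{ is torsion}\quad\text{and}\quad\Hom_\cA(X,Y)=0.$$
To extend an $\cA$-module to $\cA'$ one has to choose a null-homotopy of the map induced by $f$. Taking for $f$ the zero morphism $Y\to P[1]$, we adjoin a closed morphism $Y\to P$ of degree $0$, which can act on a module by an arbitrary chain map.

\begin{lem}\label{mod-lem}
Let $\cA'$ be an elementary modification of $\cA$.

\noindent
(i) There is an exact triangle of $\cA$-bimodules
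\begin{equation}\label{hom-tr}
\Hom_\cA(X,V)\ot_R\Hom_\cA(U,Y)\to\Hom_\cA(U,V)\to\Hom_{\cA'}(U,V).
\end{equation}
Hence $\cA'$ is proper, $\cA_K\to\cA'_K$ is an equivalence, and perfect left or right $\cA'$-modules restrict to perfect $\cA$-modules.

\noindent
(ii) There is an exact triangle of $\cA'$-bimodules
\begin{equation}\label{diag-tr}
\Hom_{\cA'}(X,-)\ot_R\Hom_{\cA'}(-,Y)[1]\to\cA'\ot_\cA\cA'\to\cA',
\end{equation}
in which the generator of the first term maps to $a\ot1-1\ot a$.
\end{lem}

\begin{proof}
(i) Filter $\Hom_{\cA'}(U,V)$ by the number of occurrences of $a$. For $m\ge1$ the $m$th quotient is
$$\Hom_\cA(X,V)\ot_R\Hom_\cA(X,Y)^{\ot(m-1)}\ot_R\Hom_\cA(U,Y)[m],$$
which is acyclic for $m\ge2$. This gives \eqref{hom-tr}. The other assertions follow because $\cA$ is proper and $Y$ is torsion.

(ii) If we forget the differential, $\cA'$ is the tensor algebra over $\cA$ of the free bimodule generated by $a$, and \eqref{diag-tr} is the usual short exact sequence for a tensor algebra. It respects the differentials since $f\ot1=1\ot f$. The filtration from (i) shows that the tensor product over $\cA$ is the derived one.
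\end{proof}

Let $\Res$ and $\Ind$ denote restriction and induction along $\cA\to\cA'$. Tensoring \eqref{diag-tr} with a right $\cA'$-module $M$, or with a left $\cA'$-module $N$, we get exact triangles
\begin{gather}
M(X)\ot_RY[1]\to\Ind\Res M\to M,\label{right-tr}\\
\Hom_{\cA'}(X,-)\ot_RN(Y)[1]\to\Ind\Res N\to N.\label{left-tr}
\end{gather}
In particular, every extension to $\cA'$ of a perfect $\cA$-module is perfect. For two right $\cA'$-modules $M$, $M'$ the triangle \eqref{right-tr} gives an exact triangle
\begin{equation}\label{ext-tr}
\Hom_{\cA'}(M,M')\to\Hom_\cA(M,M')\xrightarrow{\ \delta\ }\Hom_R(M(X),M'(Y))[-1],
\end{equation}
where $\delta(\varphi)$ is, up to sign, the commutator of $\varphi$ with the action of $a$.

Let $L=\Cone(f)$. The action of $a$ on $M$ determines a section $s:M(X)\to M(L)$ of the natural map $M(L)\to M(X)$.

\begin{lem}\label{delta-lem}
Suppose that $\Ext^*_R(M(X),M(L))$ is spanned by the classes $\varphi\circ s$ with $\varphi\in\Ext^*_\cA(M,M)$ and the classes $s\circ e$ with $e\in\Ext^*_R(M(X),M(X))$. Then for $M'=M$ the map $\delta$ in \eqref{ext-tr} is surjective on cohomology.
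\end{lem}

\begin{proof}
As a graded module, $M(L)=M(X)\oplus M(Y)[-1]$. With suitable signs, $s=(1,-a)$ and $\pi=(a,1):M(L)\to M(Y)[-1]$ are chain maps. We have $\pi s=0$ and $\delta(\varphi)=\pm\pi\varphi s$. Since $\pi$ is a split surjection of complexes, the assertion follows.
\end{proof}

\subsection{Towers over a family of curves}\label{tower-sec}

Let $\cC$ be a regular scheme, flat and projective over $R$, whose generic fiber is a curve $C$ and whose special fiber $\cC_k$ is reduced. Put $\cB=\Perf(\cC)$. This is a proper dg-category, and it contains all bounded complexes of coherent sheaves on $\cC$. Modules over $\cB_k$ are the same as quasicoherent complexes on $\cC_k$, so every sheaf on $\cC_k$ is a $k$-linear $\cB$-module.

A \emph{tower} is a finite sequence of elementary modifications $\cB\to\ldots\to\cA$. We denote an object and its images further up the tower by the same letter. Let $\Sigma\subset\cC_k$ be a closed subset. An object of $\cA$ is \emph{supported on $\Sigma$} if it lies in the thick subcategory generated by the images of complexes on $\cC$ supported on $\Sigma$. Such an object is torsion. A tower is \emph{supported on $\Sigma$} if the sources of all its modifications are.

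\begin{lem}\label{support-lem}
Let $\cB\to\ldots\to\cA$ be a tower supported on $\Sigma$, and let $U\in\cB$ be a complex whose support is disjoint from $\Sigma$. Then $\Hom_\cA(U,V)=0$ for every $V\in\cA$ supported on $\Sigma$.
\end{lem}

\begin{proof}
We use induction on the length of the tower, and we can assume that $V$ comes from $\cB$. By the induction assumption the first two terms of \eqref{hom-tr} vanish, hence so does the third.
\end{proof}

\subsection{Making a pair of objects semiorthogonal}

Fix an irreducible component $C_0$ of $\cC_k$. By the \emph{rank} of an object of a tower we mean the rank of its image in $D^b(C)$.

\begin{prop}\label{key-prop}
Let $\cB\to\ldots\to\cA$ be a tower supported on a closed subset $\Sigma$ not containing $C_0$, and let $\Omega\subset C_0$ be a finite set. Let $X\in\cA$ have rank $1$, and let $Y\in\cA$ be supported on $\Sigma$. Then there exist points $q_1,\ldots,q_m\in C_0\setminus(\Sigma\cup\Omega)$ and a continuation $\cA\to\ldots\to\cA'$ of the tower with the following properties.

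\noindent
(i) The continued tower is supported on $\Sigma\cup\{q_1,\ldots,q_m\}$, and each new step adjoins a closed morphism whose target is a shift of some $\OO_{q_i}$.

\noindent
(ii) There are morphisms $X'\to X$ and $Y'\to Y$ in $\cA'$, with cones in $\thick(\OO_{q_1},\ldots,\OO_{q_m})$, such that $\Hom_{\cA'}(X',Y')=0$.
\end{prop}

\begin{proof}
{\bf Step 1}. Consider the left module $N_0=\Hom_\cA(X,-)$. By Lemma \ref{mod-lem}(i), its restriction to $\cB$ has the form $\Hom_\cB(X^\flat,-)$, where $X^\flat$ is a perfect complex of rank $1$ on $\cC$. For a point $q\in C_0$ the complex $N_0(\OO_q)$ is dual to the derived fiber of $X^\flat$ at $q$. Hence, by semicontinuity, for all but finitely many $q$ it is isomorphic to one and the same complex $W$. This $W$ is a finite direct sum of shifts of $k$, and has Euler characteristic $1$.

Let $D$ be the derived category of complexes of $R$-modules with total cohomology of finite length. Then $\thick(W)=D$, and the class of $W$ generates $K_0(D)=\Z$. By Thomason's theorem \cite[Thm.\ 2.1]{Th}, a strictly full triangulated subcategory with thick closure $D$ is determined by the image of its Grothendieck group in $K_0(D)$. So $W$ generates $D$ without taking direct summands, that is, every object of $D$ is an iterated extension of shifts of $W$.

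The complex $V_0=N_0(Y)$ lies in $D$, because $Y$ is torsion. We conclude that there are exact triangles
$$V_i\to V_{i-1}\xrightarrow{\ \gamma_i\ }W[n_i],\qquad i=1,\ldots,m,$$
with $V_m=0$. Choose distinct points $q_1,\ldots,q_m\in C_0\setminus(\Sigma\cup\Omega)$ with $N_0(\OO_{q_i})\simeq W$, and put $P_i=\OO_{q_i}[n_i]$.

\noindent
{\bf Step 2}. Starting from $\cA^0=\cA$, $Y_0=Y$ and $N_0$, we construct a tower $\cA^i$ and an object $Y_i\in\cA^i$, both supported on $\Sigma\cup\{q_1,\ldots,q_i\}$, together with a left $\cA^i$-module $N_i$ extending $N_{i-1}$, such that $N_i(Y_i)\simeq V_i$.

By Lemma \ref{support-lem}, we have $\Hom_{\cA^{i-1}}(P_i,Y_{i-1})=0$. So adjoining a closed morphism $c_i:Y_{i-1}\to P_i$ is an elementary modification, which we take to be $\cA^i$. Represent $N_{i-1}$ by a semifree module, and extend it to $N_i$ by letting $c_i$ act by a chain map representing
$$N_{i-1}(Y_{i-1})\simeq V_{i-1}\xrightarrow{\ \gamma_i\ }W[n_i]\simeq N_{i-1}(P_i).$$
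Then $Y_i=\Cone(c_i)[-1]$ satisfies $N_i(Y_i)\simeq V_i$.

By \eqref{left-tr}, each $N_i$ is perfect, so $N_i=\Hom_{\cA^i}(X_i,-)$ for some object $X_i$, with $X_0=X$. The same triangle shows that the map $\Ind N_{i-1}\to N_i$ corresponds to a morphism $X_i\to X_{i-1}$ with cone in $\thick(P_i)$. It remains to put $\cA'=\cA^m$, $X'=X_m$ and $Y'=Y_m$, so that $\Hom_{\cA'}(X',Y')\simeq V_m=0$.
\end{proof}

\section{Degenerations of compact type}\label{curves-sec}

In this section and the next one $\cC$ is as in Section \ref{tower-sec}, and we assume in addition that $\cC_k=C_0\cup\ldots\cup C_n$ is a nodal curve with smooth components whose dual graph is a tree. We take $C_0$ as the root and put
$$I=\{1,\ldots,n\},\qquad \Sigma_0=\bigcup_{v\in I}C_v,\qquad F_v=\OO_{C_v}.$$
Let $g_v$ be the genus of $C_v$ and $d_v$ the number of nodes on it. Thus $C_v^2=-d_v$, and a vertex $v\in I$ has $d_v-1$ children.

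\subsection{The $\Ext$-algebra of the components}

Using the resolution $\OO(-C_v)\to\OO$ of $F_v$ we find that
$$\Ext^*(F_v,F_v)=H^*(C_v,\OO)\oplus H^*(C_v,\OO(C_v)|_{C_v})[-1].$$
So for $v\in I$ the dimensions of $\Ext^i(F_v,F_v)$ for $i=0,1,2$ are
\begin{equation}\label{dim-eq}
1,\qquad g_v,\qquad g_v+d_v-1.
\end{equation}
For $w\ne v$ we have $\Ext^*(F_v,F_w)=k[-1]$ if $v$ and $w$ are adjacent, and $\Ext^*(F_v,F_w)=0$ otherwise. For adjacent $v$, $w$ let $\nu_{vw}\in\Ext^2(F_v,F_v)$ be the composition of generators $F_v\to F_w[1]\to F_v[2]$.

\begin{lem}\label{nu-lem}
For $v\in I$ the classes $\nu_{vw}$, where $w$ runs over the children of $v$, are linearly independent.
\end{lem}

\begin{proof}
Let $x_w=C_v\cap C_w$. Let $N$ be the line bundle on the union of $C_v$ and its children which restricts to $\OO(\sum x_w)$ on $C_v$ and to $\OO$ on each $C_w$. The sequence
$$0\to F_v\to N\to\bigoplus_w F_w\to0$$
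does not split at any $x_w$. So the connecting map $\bigoplus_w\Ext^1(F_v,F_w)\to\Ext^2(F_v,F_v)$ sends generators to nonzero multiples of the classes $\nu_{vw}$.

The map $N\to N(C_v)$ has kernel $F_v$, and its cokernel is a line bundle of degree $-1$ on $C_v$. Hence $\Ext^1(F_v,N)=H^1(F_v)$ has dimension $g_v$. The map $\Ext^1(F_v,F_v)\to\Ext^1(F_v,N)$ is injective since $\Ext^0(F_v,F_w)=0$, so it is bijective by \eqref{dim-eq}. Therefore the connecting map is injective.
\end{proof}

\subsection{Some complexes supported on the special fiber}

Since $R$ is henselian, every smooth point of $\cC_k$ lies on a section of $\cC\to\Spec R$. Hence the restrictions of a line bundle on $\cC$ to the components can be prescribed arbitrarily. Let us call a complex $U$ on $\cC$ \emph{invisible} if $F_w(U)=\Hom(U,F_w)=0$ for all $w\in I$. For a line bundle $E$ we have $F_w(E)=R\Gamma(C_w,E^{-1})$. So $E$ is invisible if $E^{-1}|_{C_w}$ is a general line bundle of degree $g_w-1$ for each $w\in I$.

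\begin{lem}\label{triangle-lem}
For every $v\in I$ there is an exact triangle $Y_v\to T_v\to L_v$ of complexes supported on $\Sigma_0$ with the following properties.

\noindent
(i) We have $F_w(T_v)=F_w(Y_v)=0$ for $w\in I\setminus\{v\}$, while $F_v(T_v)\simeq k$ and $F_v(Y_v)\simeq k^{g_v}$, both in degree $0$.

\noindent
(ii) The map $F_v(L_v)\to F_v(T_v)\simeq k$ has a unique section $s$ in the derived category of $R$-modules. In particular, the map $F_v(T_v)\to F_v(Y_v)$ is zero.

\noindent
(iii) The space $\Ext^*_R(k,F_v(L_v))$ is spanned by the classes $\varphi\circ s$ with $\varphi\in\Ext^*(F_v,F_v)$ and $s\circ e$ with $e\in\Ext^*_R(k,k)$.
\end{lem}

\begin{proof}
{\bf Step 1}. For $u\in I$ let $\Theta_u$ be the sum of $C_u$ and all its descendants. Then $\Theta_u\cdot C_w$ equals $-1$ for $w=u$, equals $1$ if $w$ is the parent of $u$, and is zero otherwise. Let $\Delta$ be the sum of the $\Theta_u$ over the vertices $u\in I$ on the path from the root to $v$. This is an effective divisor supported on $\Sigma_0$, and
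$$\Delta\cdot C_v=-1,\qquad \Delta\cdot C_w=0\ \text{ for }w\in I\setminus\{v\}.$$

Write $h=g_v$. Let $D$ be the sum of $h$ sections passing through $h$ general points of $C_v$. Then $R\Gamma(C_v,\OO(D))=k$, and $R\Gamma(C_v,\OO(D+\Delta))=0$ because $\OO(D+\Delta)|_{C_v}$ is general of degree $h-1$. Next, choose line bundles $L$ and $M$ on $\cC$ such that
\begin{itemize}
\item $L|_{C_v}=\OO_{C_v}$, and $L^{-1}|_{C_w}$ is general of degree $g_w-1$ for $w\in I\setminus\{v\}$;
\item $M^{-1}|_{C_w}$ is general of degree $g_w-1$ for all $w\in I$.
\end{itemize}
The divisor $D+h\Delta$ has degree $0$ on every $C_w$ with $w\in I$. So the line bundles $L(-D-\Delta)$, $M$ and $M(D+h\Delta)$ are invisible. Put
$$T_v=L(-D)/L(-D-\Delta),\qquad Y_v=\bigl(M(D+h\Delta)/M(D)\bigr)[-2].$$
Both are supported on $\Sigma_0$. The natural morphisms
$$L(-D)\to T_v\qquad\text{and}\qquad Y_v[1]\to M(D)\to M(D)|_D\simeq L|_D$$
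have invisible cones. Thus $F_w(T_v)\simeq F_w(L(-D))$ and $F_w(Y_v)\simeq F_w(L|_D[-1])$, which gives (i).

\noindent
{\bf Step 2}. Define $Y_v\to T_v$ as the composition
$$Y_v\to L|_D[-1]\to L(-D)\to T_v,$$
where the middle arrow is the connecting morphism, whose cone is $L$. Let $L_v$ be the cone of the composition. We obtain morphisms
$$L\leftarrow\Cone(Y_v\to L(-D))\to L_v$$
with invisible cones, compatible with the morphisms from $L(-D)$ and $T_v$. So in (ii) and (iii) we can replace $T_v\to L_v$ by $L(-D)\to L$. Then (ii) holds because $F_v(L)=R\Gamma(C_v,\OO)\simeq k\oplus k^h[-1]$, and $H^0(C_v,\OO)\to H^0(C_v,\OO(D))$ is an isomorphism.

\noindent
{\bf Step 3}. We have $\Hom_R(k,F_v(L))=\Hom(L|_{\cC_k},F_v)$, and $s$ corresponds to the restriction map $L|_{\cC_k}\to L|_{C_v}=F_v$. This map lifts to the inclusion of resolutions
$$[L(-\cC_k)\to L]\ \hookrightarrow\ [L(-C_v)\to L].$$
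Hence $\varphi\mapsto\varphi\circ s$ is the map
$$H^*(\OO_{C_v})\oplus H^*(\OO(C_v)|_{C_v})[-1]\to H^*(\OO_{C_v})\oplus H^*(\OO(\cC_k)|_{C_v})[-1]$$
which is the identity on the first summand and is induced by an inclusion of line bundles on the second. Such an inclusion is surjective on $H^1$. So the cokernel is spanned by the one-dimensional space $H^0(\OO(\cC_k)|_{C_v})[-1]$.

A generator $e$ of $\Ext^1_R(k,k)$ acts on the resolution $[L\xrightarrow{t}L]$ of $L|_{\cC_k}$ by the identity map from the first term to the second. Therefore $s\circ e$ spans this one-dimensional space, and (iii) follows.
\end{proof}

\section{Construction of the model}\label{model-sec}

We are going to build a tower over $\cB$, together with $k$-linear modules $Z_v$, $v\in I$, which are extended at each step. Choose distinct points $p_v\in C_0\setminus\Sigma_0$, $v\in I$, and put
$$\Omega=\{p_v\mid v\in I\},\qquad Q_v=\OO_{p_v}.$$
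Over $\cB$ we set $Z_v=F_v\oplus Q_v$. By \eqref{right-tr}, all the extensions of $Z_v$ will be perfect. The sheaves $F_u$ and $Q_v$ have disjoint supports, so at each step restriction to $\cB$ followed by projection gives maps
\begin{equation}\label{forget-eq}
\Ext^*(Z_u,Z_v)\to\Ext^*_\cB(F_u,F_v)
\end{equation}
compatible with composition.

\subsection{Targets of rank one}\label{rank-sec}

We would like to adjoin a null-homotopy of $Y_v\to T_v$. However, Proposition \ref{key-prop} requires a target of rank $1$. So we first make it possible to replace $T_v$ by such an object.

Let $\sigma_v$ be a section through $p_v$, and put $S_v=\OO_{\sigma_v}[-1]$. Adjoin, one after another, closed morphisms
$$b_v:T_v\to S_v,\qquad v\in I.$$
By Lemma \ref{support-lem}, this is a tower supported on $\Sigma_0$. Let $\cB'$ be its last term.

We have $Z_w(S_v)=Z_w(T_v)=0$ for $w\ne v$, and
$$Z_v(S_v)\simeq Q_v(S_v)\simeq k[1]\oplus k,\qquad Z_v(T_v)\simeq F_v(T_v)\simeq k.$$
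Let $b_v$ act on $Z_v$ by a $k$-linear chain map $\tau:Q_v(S_v)\to F_v(T_v)$ which is an isomorphism on $H^0$, and by zero on the other $Z_w$.

\begin{lem}\label{rank-lem}
(i) Over $\cB'$ all the maps \eqref{forget-eq} are isomorphisms.

\noindent
(ii) For each $v\in I$ there is an object $X_v\in\cB'$ of rank $1$ with $Z_w(X_v)=0$ for $w\ne v$, and a morphism $S_v\to X_v$, such that $T_v\to S_v\to X_v$ induces an isomorphism $Z_v(X_v)\to Z_v(T_v)$.
\end{lem}

\begin{proof}
(i) By \eqref{ext-tr}, adjoining $b_v$ changes only $\Hom(Z_v,Z_v)$, which becomes the fiber of
$$\delta:\Hom(F_v,F_v)\oplus\Hom(Q_v,Q_v)\to\Hom_R(Q_v(S_v),k).$$
It is enough to show that $\delta$ is an isomorphism on the second summand. There it coincides, up to sign, with the value at $U=Q_v$ of the natural map
$$\Hom_\cB(U,Q_v)\to\Hom_R(\Hom_\cB(S_v,U),k),\qquad\varphi\mapsto\bigl(\psi\mapsto\tau(\varphi\psi)\bigr).$$
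Since $Q_v=S_v[1]\ot_Rk$ lies in $\thick(S_v)$, it suffices to check that this map is an isomorphism for $U=S_v$. We have $\Ext^*(S_v,S_v)=R[\eta]/(\eta^2)$ with $\deg\eta=1$, and $\Ext^*(S_v,Q_v)$ is its reduction modulo $t$, shifted by $1$. The functional $\tau$ is the coefficient of $\eta$, up to a nonzero scalar. The resulting pairing is perfect, as required.

(ii) Let $E$ be an invisible line bundle, so that $Z_w(E)\simeq Q_w(E)=k$ for all $w\in I$. Let $e_w:S_w\to E$ be a generator of $\Ext^1(\OO_{\sigma_w},E)\simeq R$. The resolution $\OO(-\sigma_w)\to\OO$ shows that $e_w$ maps $Q_w(E)$ isomorphically onto $H^0(Q_w(S_w))$. So $e_wb_w:T_w\to E$ induces an isomorphism $Z_w(E)\to Z_w(T_w)$. It follows that
$$X_v=\Cone\Bigl(\bigoplus_{w\ne v}T_w\xrightarrow{(e_wb_w)}E\Bigr),$$
with the morphism $S_v\xrightarrow{e_v}E\to X_v$, has the required properties.
\end{proof}

\subsection{Removing the spaces $H^1(C_v,\OO)$}

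\begin{prop}\label{kill-prop}
There is a continuation $\cB'\to\ldots\to\cA$ of the tower, with $k$-linear extensions of the modules $Z_v$ to $\cA$, such that the following holds over $\cA$.

\noindent
(a) For $u\ne v$ the space $\Ext^*(Z_u,Z_v)$ is $k[-1]$ if $u$ and $v$ are adjacent, and is zero otherwise.

\noindent
(b) The space $\Ext^*(Z_v,Z_v)$ has a $k$-basis consisting of the identity and of the compositions of generators $Z_v\to Z_w[1]\to Z_v[2]$, where $w$ runs over the children of $v$.
\end{prop}

\begin{proof}
We treat the vertices $v\in I$ one at a time. The treatment of $v$ will change only $\Ext^*(Z_v,Z_v)$, and will keep the tower supported on the union of $\Sigma_0$ and a finite set disjoint from $\Omega$. So when we come to $v$, the map \eqref{forget-eq} for $u=v$ is still an isomorphism.

\noindent
{\bf Step 1}. Apply Proposition \ref{key-prop} to the tower built so far and to $X_v$, $Y_v$ and $\Omega$. We get points $q_i$ and morphisms $X'\to X_v$ and $Y'\to Y_v$, with cones in $\thick(\OO_{q_1},\ldots,\OO_{q_m})$, such that $\Hom(X',Y')=0$.

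Let the new closed morphisms act on all $Z_w$ by zero. Since $Z_w(\OO_{q_i})=0$, the triangle \eqref{ext-tr} shows that none of the spaces $\Ext^*(Z_u,Z_w)$ changes. For the same reason the maps $Z_w(X_v)\to Z_w(X')$ and $Z_w(Y_v)\to Z_w(Y')$ are isomorphisms.

By Lemma \ref{support-lem}, we have $\Hom(S_v,\OO_{q_i})=0$ in the continued tower. Hence $S_v\to X_v$ lifts to a morphism $S_v\to X'$, and we can form the composition
$$f:Y'\to Y_v\to T_v\xrightarrow{\ b_v\ }S_v\to X'.$$

\noindent
{\bf Step 2}. Adjoin a null-homotopy of $f$. This is an elementary modification, since $Y'$ is supported on $\Sigma_0\cup\{q_1,\ldots,q_m\}$ and $\Hom(X',Y')=0$.

For $w\ne v$ we have $Z_w(X')=Z_w(Y')=0$. By Lemma \ref{rank-lem}(ii), the map $Z_v(X')\to Z_v(Y')$ is isomorphic to $F_v(T_v)\to F_v(Y_v)$, which is zero by Lemma \ref{triangle-lem}(ii). A map of complexes of vector spaces which vanishes on cohomology is null-homotopic. So all $Z_w$ extend to $k$-linear modules over the new category. By \eqref{ext-tr}, only $\Hom(Z_v,Z_v)$ changes, and it becomes the fiber of
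$$\delta:\Hom(Z_v,Z_v)\to\Hom_R(k,k^{g_v})[-1].$$

We claim that $\delta$ is surjective on cohomology. The morphisms
$$\Cone(f)\leftarrow\Cone(Y'\to T_v)\to L_v$$
become isomorphisms after applying $Z_v$. They identify the map $Z_v(\Cone(f))\to Z_v(X')$ with $F_v(L_v)\to F_v(T_v)$, compatibly with the action of $\Ext^*(Z_v,Z_v)\simeq\Ext^*(F_v,F_v)$. By the uniqueness in Lemma \ref{triangle-lem}(ii), the section defined by our null-homotopy corresponds to $s$. The claim now follows from Lemma \ref{triangle-lem}(iii) and Lemma \ref{delta-lem}.

The target of $\delta$ has cohomology $k^{g_v}$ in degrees $1$ and $2$, and no other cohomology. By \eqref{dim-eq}, the new space $\Ext^*(Z_v,Z_v)$ has dimensions $1$, $0$, $d_v-1$ in degrees $0$, $1$, $2$, and it embeds into $\Ext^*(F_v,F_v)$ via \eqref{forget-eq}.

\noindent
{\bf Step 3}. When all the vertices have been treated, the maps \eqref{forget-eq} with $u\ne v$ are still isomorphisms, which gives (a). The $d_v-1$ compositions in (b) map to nonzero multiples of the classes $\nu_{vw}$. By Lemma \ref{nu-lem} they are linearly independent, so they form a basis of $\Ext^2(Z_v,Z_v)$.
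\end{proof}

\subsection{An exceptional collection}

Let $\cT\subset\cA$ be the full subcategory of objects $U$ with $\Hom(Z_v,U)=0$ for all $v\in I$.

\begin{lem}\label{exc-lem}
The inclusion $\cT\subset\cA$ has a left adjoint $j:\cA\to\cT$, whose kernel is $\thick(Z_v\mid v\in I)$.
\end{lem}

\begin{proof}
We prove this by induction on $|I|$, for any proper $\cA$ and any objects $Z_v$, indexed by a rooted forest $I$, that satisfy (a) and (b) of Proposition \ref{kill-prop}.

Let $l\in I$ be a vertex without children. Then $\Ext^*(Z_l,Z_l)=k$, and $\Ext^*(Z_l,U)$ is finite-dimensional for every $U$. So the inclusion of the right orthogonal $Z_l^\perp$ has the left adjoint
$$U\mapsto U'=\Cone\bigl(\Hom(Z_l,U)\ot_kZ_l\to U\bigr),$$
whose kernel is $\thick(Z_l)$. It is enough to check that the objects $Z'_v\in Z_l^\perp$, $v\ne l$, satisfy (a) and (b) for the forest $I\setminus\{l\}$.

We have $\Hom(Z'_u,Z'_v)=\Hom(Z_u,Z'_v)$, and $Z'_v=Z_v$ unless $v$ is the parent of $l$. If $v$ is the parent, there is an exact triangle
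$$\Hom(Z_u,Z_l)[-1]\to\Hom(Z_u,Z_v)\to\Hom(Z'_u,Z'_v).$$
Its first term vanishes for $u\ne v,l$. For $u=v$ it maps isomorphically onto the line spanned by $Z_v\to Z_l[1]\to Z_v[2]$. So the only effect of the functor $U\mapsto U'$ on our $\Ext$-algebra is to kill this basis element, as required.
\end{proof}

Thus $\cT$ is proper and $j$ is a Verdier localization. Let $\phi:\cB\to\cA\to\cT$ be the composition. Its image generates $\cT$. Since the $Z_v$ are torsion, $\phi$ induces an equivalence $D^b(C)\simeq\Perf(\cT_K)$.

\subsection{Smoothness}

Let $\cC'$ be either $\Spec R$ or another family of the same kind as $\cC$, and let $\phi':\Perf(\cC')\to\cT'$ be any dg-functor. Bimodules over $\Perf(\cC')$ and $\Perf(\cC)$ are the same as quasicoherent complexes on $\cC\times_R\cC'$, and perfect bimodules correspond to perfect complexes. For $\cC'=\cC$ the diagonal bimodule corresponds to the structure sheaf of the diagonal (see \cite[Sec.\ 8.3]{Toen1}). We use the subscript $!$ for induction of modules and bimodules.

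\begin{prop}\label{perfect-prop}
For every bounded complex of coherent sheaves $H$ on $\cC\times_R\cC'$ the bimodule $(\phi\ot\phi')_!H$ is perfect.
\end{prop}

\begin{proof}
{\bf Step 1}. We claim that for every node $x\in\cC_k$ the $k$-linear module $\phi_!\OO_x$ is perfect over $\cT_k$.

Consider the triangle \eqref{right-tr} for $M=Z_v$ at any step of the tower. It is a triangle of $k$-linear modules. Its first term is a shift of $Z_v(X)\ot_k(Y\ot_Rk)$, which is perfect over the special fiber of that step. By induction, the map $\phi_!(F_v\oplus Q_v)\to j_!Z_v$ has a cone which is perfect over $\cT_k$. But $j_!Z_v=0$. Hence $\phi_!F_v$ is perfect over $\cT_k$.

The node $x$ lies on some $C_v$ with $v\in I$. On $C_v$ it is linearly equivalent to a divisor supported at smooth points of $\cC_k$. So $\OO_x$ lies in the triangulated subcategory generated by $F_v$ and by perfect complexes on $\cC_k$. This proves the claim.

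\noindent
{\bf Step 2}. The scheme $\cC\times_R\cC'$ is regular outside the finite set $\Xi$ of pairs of nodes $(x,x')$. By \cite[Prop.\ 5.2.2]{TT}, the restriction of $H\oplus H[1]$ to the complement of $\Xi$ extends to a perfect complex. The bounded derived category of this complement is the quotient of that of $\cC\times_R\cC'$ by the complexes supported on $\Xi$. Hence $H$ lies in the thick subcategory generated by perfect complexes and by the sheaves $\OO_{(x,x')}$. So we can assume that $H=\OO_{(x,x')}$.

The corresponding bimodule is $\OO_x\ot_kN$, where $N$ is the left module sending a complex on $\cC'$ to its derived fiber at $x'$. Since $\cC'$ is regular, $N$ is perfect over $\Perf(\cC')$. We have $(\phi\ot\phi')_!H=\phi_!\OO_x\ot_k\phi'_!N$. By Step 1, this lies in the thick subcategory generated by the bimodules
$$(U\ot_Rk)\ot_k\phi'_!N=U\ot_R\phi'_!N,\qquad U\in\cT,$$
and these are perfect.
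\end{proof}

\begin{thm}\label{main-thm}
Let $R$ be a henselian discrete valuation ring with algebraically closed residue field and fraction field $K$. Let $C$ be a curve of genus $\ge2$ over $K$ whose Jacobian has good reduction. Then $D^b(C)$ has good reduction. More precisely, for every generator $G$ of $D^b(C)$ there is a smooth and proper dg-algebra $A$ over $R$ such that $A\ot_RK$ is quasi-isomorphic to the dg-algebra $\Hom(G,G)$.
\end{thm}

\begin{proof}
By \cite[Thm.\ 2.4]{DM}, the minimal regular model $\cC$ of $C$ has a reduced nodal special fiber. The toric rank of the reduction of the Jacobian is the first Betti number of the dual graph. So this graph is a tree, and the components are smooth. Thus we have the proper category $\cT$ and the functor $\phi:\cB\to\cT$ constructed above.

Proposition \ref{perfect-prop}, applied to the diagonal, shows that the $\cT$-bimodule $\cT\ot_\cB\cT$ is perfect. Inducing to $\cT$ the triangles \eqref{diag-tr} for all steps of the tower, we deduce that $\cT\ot_\cA\cT$ is perfect. Since $j$ is a localization, $\cT\ot_\cA\cT\simeq\cT$. So $\cT$ is smooth.

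Finally, extend $G$ to an object $G_1\in\cB$, and let $G_2$ be a generator of $\cB$. Then $\widetilde G=G_1\oplus(G_2\ot_Rk)$ has generic fiber $G$, and it generates $\cB$. Indeed, on a module right orthogonal to $G_2\ot_Rk$ the element $t$ acts invertibly, so if this module is also orthogonal to $G_1$, it is zero. Hence $\phi(\widetilde G)$ generates $\cT$, and we take for $A$ its dg-algebra of endomorphisms.
\end{proof}

\section{The criterion and its consequences}\label{criterion-sec}

\subsection{The converse}

We will use To\"en's theorem \cite{Toen2} that a smooth and proper dg-algebra over a filtered colimit of rings is defined, as a smooth and proper dg-algebra, over one of these rings. The same holds for quasi-isomorphisms between such algebras and for perfect bimodules over them.

\begin{prop}\label{converse-prop}
Assume that $K$ is complete of characteristic zero. Let $V$ be a smooth projective variety over $K$ such that $D^b(V)$ has good reduction, and let $C$ be a curve such that $D^b(C)$ is a semiorthogonal component of $D^b(V)$. Then $\Jac(C)$ has good reduction.
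\end{prop}

\begin{proof}
Let $A$ be a smooth and proper model of $D^b(V)$ over $R$.

Assume first that $k$ has characteristic $p>0$, and let $\mathbf C$ be the completed algebraic closure of $K$. Matsumoto \cite[Main Theorem]{Mat} proved that if a smooth and proper category over $R$ has a geometric realization over $\mathbf C$, then the homotopy groups of the $K(1)$-local $K$-theory of its fiber over $\mathbf C$, tensored with $\Q$, are crystalline Galois representations. So $\pi_1L_{K(1)}K(V_{\mathbf C})\ot\Q$ is crystalline. By additivity and Thomason's spectral sequence \cite{Th-et}, it contains $H^1(C_{\mathbf C},\Q_p(1))$ as a direct summand. An abelian variety with crystalline Tate module has good reduction (see \cite{CI}; for an arbitrary perfect residue field combine \cite[Cor.\ 2.2.6]{Kisin} with \cite[Sec.\ 5]{SGA7}).

Now assume that $k$ has characteristic zero. By N\'eron desingularization, $R$ is a filtered colimit of smooth $\Q[t]$-algebras. So there is such an algebra $S\to R$ over which $A$ is defined, and such that $C$ and the semiorthogonal decomposition are defined over $S[1/t]$.

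The periodic cyclic homology $HP_1(A/S)$ is a finitely generated $S$-module with an integrable Gauss--Manin connection. This connection is functorial, and for smooth projective families it is the classical connection on de Rham cohomology (see \cite{Getzler}, \cite{PVV}, \cite{Antieau}). Thus $HP_1(A/S)$ is a flat vector bundle on $\Spec S$ whose restriction to $t\ne0$ contains $H^1_{dR}$ of our family of curves as a horizontal direct summand.

It follows that over the complex numbers the local system $H^1$ of this family has trivial monodromy around the divisor $t=0$. So the finite \'etale covers of $\Spec S[1/t]$ formed by the torsion points of the Jacobians extend to finite \'etale covers of $\Spec S$. Pulling back to $R$, we see that the Tate module of $\Jac(C)$ is unramified. By \cite[Thm.\ 1]{ST}, $\Jac(C)$ has good reduction.
\end{proof}

\begin{thm}\label{criterion-thm}
Let $K$ be a complete discretely valued field of characteristic zero with algebraically closed residue field $k$, and let $\ell$ be a prime invertible in $k$. For a curve $C$ of genus $\ge2$ over $K$ the following are equivalent:

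\noindent
(i) $D^b(C)$ has good reduction;

\noindent
(ii) $\Jac(C)$ has good reduction;

\noindent
(iii) the Galois representation $H^1(C_{\overline K},\Q_\ell)$ is unramified.
\end{thm}

\begin{proof}
Theorem \ref{main-thm} and Proposition \ref{converse-prop} show that (i) is equivalent to (ii). The equivalence of (ii) and (iii) is \cite[Thm.\ 1]{ST}.
\end{proof}

\subsection{Higher dimensions and global bases}

\begin{cor}\label{gluing-cor}
Let $K$ be as in Theorem \ref{criterion-thm}, and let $V$ be a smooth projective variety over $K$. Suppose that $D^b(V)$ has a semiorthogonal decomposition in which each component is either $D^b(\Spec K)$ or $D^b(C_i)$ for a curve $C_i$ of genus $\ge2$. Then $D^b(V)$ has good reduction if and only if all the Jacobians $\Jac(C_i)$ have good reduction.
\end{cor}

\begin{proof}
Necessity is Proposition \ref{converse-prop}. For sufficiency, let $\cT_1,\cT_2,\ldots$ be the models of the components, where we use $\Perf(R)$ for a point and the category of Section \ref{model-sec} for a curve. Any bounded coherent complex on a product of generic fibers extends to the product of the regular models. So by Proposition \ref{perfect-prop} every perfect bimodule over $(\cT_i)_K$ and $(\cT_j)_K$ extends to a perfect bimodule over $\cT_i$ and $\cT_j$.

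Suppose that we have a smooth and proper model $\cT=\langle\cT_1,\ldots,\cT_m\rangle$ of the subcategory generated by the first $m$ components. Among the perfect bimodules over $\cT_K$ and $(\cT_{m+1})_K$, those which extend to perfect bimodules over $R$ form a dense triangulated subcategory. By additivity of $K_0$ and the previous paragraph, its classes fill the whole Grothendieck group. By \cite[Thm.\ 2.1]{Th}, it contains the gluing bimodule. Gluing $\cT$ and $\cT_{m+1}$ along a perfect extension of this bimodule gives a smooth and proper model for the first $m+1$ components (see \cite[Thm.\ 3.24]{LS}).
\end{proof}

After a finite extension of $K$ this applies, for example, to smooth intersections of two quadrics in $\mathbb P^{2g+1}$ for $g\ge2$ (see \cite{BO-sod}), and to prime Fano threefolds of genus $7$, $9$ and $10$ (see \cite{Kuz}).

\begin{cor}\label{global-cor}
Let $B$ be the spectrum of the ring of integers of a number field, or a curve over an algebraically closed field, and let $E$ be its field of rational functions. Let $C$ be a curve of genus $\ge2$ over $E$ whose Jacobian has good reduction at every closed point of $B$. Then there is a finite extension $E'/E$ such that $D^b(C_{E'})$ is the generic fiber of a smooth and proper dg-category over the normalization of $B$ in $E'$.
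\end{cor}

\begin{proof}
Let $A=\Hom(G,G)$ for a generator $G$ of $D^b(C)$. It has a smooth and proper model $A_U$ over a dense open subset $U\subset B$. For each $b\notin U$, Theorem \ref{main-thm} gives a model of $A$ over the strict henselization of $B$ at $b$. By To\"en's theorem this model, together with the identification of its generic fiber, is defined over a local ring above $b$ in some finite separable extension of $E$.

Let $E'$ be a finite Galois extension containing all these extensions. Applying Galois conjugation, we obtain models of $A\ot_EE'$ over the local rings of all points above $B\setminus U$. Each of them extends to a Zariski neighborhood of its point. After shrinking this neighborhood, the extension agrees with the pull-back of $A_U$ away from that point. It remains to glue these models.
\end{proof}

\begin{rems}\label{final-rems}
1. An abelian variety with complex multiplication acquires good reduction everywhere over some number field (see \cite{ST}). So Corollary \ref{global-cor} applies to every curve of genus $\ge2$ whose Jacobian has complex multiplication, for example to the Fermat curves of degree $\ge4$.

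\noindent
2. Over the complex numbers the moduli space of curves of genus $2$ is affine, while the moduli space of principally polarized abelian surfaces contains complete curves through its general point. By Corollary \ref{global-cor}, there is a smooth and proper family of dg-categories over a complete curve whose general fibers are the derived categories of curves of genus $2$ with varying moduli. No such family of smooth curves exists.

\noindent
3. Our model depends on many choices. We do not know whether there is a canonical one, or whether it can be embedded into the derived category of a smooth projective scheme over $R$. When $K$ has positive characteristic we have not proved the converse to Theorem \ref{main-thm}.
\end{rems}

\end{document}
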